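\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bL}{\mathbf\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\FM}[1]{\textup{\textbf{(FM.$#1$)}}}

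\title{Multi-Particle Anderson Localisation on Graphs of Exponential Growth:\\
the Transition on the Bethe Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove spectral and dynamical localisation, at large disorder, for $N$
quantum particles with a finite-range interaction on an arbitrary graph of
bounded degree. The earlier results known to us, beginning with \cite{CS09} and
\cite{AW09}, concern graphs of polynomial growth. Ours covers trees, hyperbolic
lattices, expanders and all Cayley graphs of finitely generated groups. The
disorder threshold is polynomial in the degree and independent of the strength
of the interaction. We use the induction on the number of particles of
Chulaevsky and Suhov, but replace the induction on the length scale by one
linear inequality, in which the size of the decoupled region is set by the
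current diameter of the configuration.

On the Bethe lattice we also show that the absolutely continuous spectrum of
the non-interacting system survives every finite-range interaction. Hence the
interacting system has an Anderson transition for every $N$: it has extended
states at weak disorder and pure point spectrum at strong disorder.
\end{abstract}

\section{Introduction and the main results}

For one particle in a strong random potential, the geometry of the underlying
graph hardly matters: the Fractional-Moment Method (FMM) of Aizenman and
Molchanov \cite{AM93} gives localisation on any graph of bounded degree. This
includes the Bethe lattice, the classical setting for the Anderson transition
\cite{AAT73,K98,AW13}.

For interacting particles much less is known. Localisation of $N$ particles on
$\Z^d$ was proved by Chulaevsky and Suhov \cite{CS09} with the multi-scale
analysis (MSA), and independently by Aizenman and Warzel \cite{AW09} with the
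FMM. Later work strengthened the conclusions \cite{KN13}, admitted interactions
of infinite range \cite{FW15,CS17} and long-range hopping \cite{JS25}, and
treated the XXZ chain in bounded energy windows \cite{EK22,EK26}. General graphs
are considered in \cite{CS17}, under the assumption of polynomial growth. We
know of no such theorem on a regular tree, even for $N=2$.

The obstacle is common to the MSA and to the multi-particle FMM. Both pass from
a scale $L$ to a larger scale, and at each step both pay a power of the volume
of a ball. If the volume grows exponentially, every step takes at least a fixed
amount off the decay rate, and no initial rate survives infinitely many steps.
The purpose of this paper is to remove this obstacle.

Let $\cV$ be the vertex set of a connected graph, finite or infinite, in which
all degrees are at most $K$, where $K\ge2$. Write $d(u,v)$ for the graph
distance and $B_R(u)$ for the closed ball, so that $|B_R(u)|\le K^{R+1}$.
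Boldface letters denote configurations $\bx=(x_1,\dots,x_n)\in\cV^n$ and other
multi-particle objects. The vertices $x_j$ are called positions, and
$\Pi\bx=\{x_1,\dots,x_n\}$. We write $\bx\sim\by$ if $\by$ is obtained from
$\bx$ by moving one particle along an edge. The $n$-particle Hamiltonian,
$1\le n\le N$, is
\begin{equation}\label{H}
 \bH^{(n)}\phi(\bx)=\sum_{\by\sim\bx}\phi(\by)
 +\Big[U(\bx)+g\sum_{j=1}^nV(x_j;\omega)\Big]\phi(\bx),
 \qquad U(\bx)=\sum_{i<j}\Phi(x_i,x_j).
\end{equation}
We make two assumptions throughout.

\smallskip\noindent
(i) \emph{The variables $V(u)$, $u\in\cV$, are IID, with a bounded density
$\rho$ supported in $[-1,1]$.}

\smallskip\noindent
(ii) \emph{The function $\Phi:\cV\times\cV\to\R\cup\{+\infty\}$ is symmetric,
its finite values form a bounded set, and $\Phi(u,v)=0$ when $d(u,v)>r_0$.
Here $r_0\ge0$ is an integer.}

\smallskip\noindent
The value $+\infty$ describes a hard core. Configurations with $U=+\infty$ are
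deleted from every set of configurations below, and $\bH^{(n)}$ is a bounded
self-adjoint operator on the $\ell^2$-space of the remaining ones.

We use three distances between configurations:
\begin{gather*}
 d(\bx,\by)=\max_j d(x_j,y_j),\qquad
 d_S(\bx,\by)=\min_{\pi\in\mathfrak S_n}\max_j d(x_j,y_{\pi(j)}),\\
 d_H(\bx,\by)=\max\Big\{\max_j d(x_j,\Pi\by),\ \max_j d(y_j,\Pi\bx)\Big\}.
\end{gather*}
Clearly $d_H\le d_S\le d$. Set $\diam\bx=\max_{i,j}d(x_i,x_j)$ and
$\|\bx\|=\max_jd(o,x_j)$, where $o$ is a fixed vertex. Localisation is measured
by the eigenfunction correlator
\begin{equation}\label{Q}
 Q(\bx,\by)=\sup_{|f|\le1}
 \big|\langle\delta_\bx,f(\bH^{(N)})\delta_\by\rangle\big|,
\end{equation}
the supremum being over Borel functions. It dominates the transition amplitude
from $\by$ to $\bx$ at all times. Our main result is

\begin{Thm}\label{main}
There exist $c>0$ and $C<\infty$, depending only on $N$, $r_0$ and
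$\|\rho\|_\infty$, such that the following holds on every graph of degree at
most $K$ whenever $|g|\ge K^C$.

\smallskip\noindent
{\rm(A)} For all $N$-particle configurations $\bx,\by$,
\begin{equation}\label{corr}
 \E\,Q(\bx,\by)\le|g|^{-c\,d_H(\bx,\by)}.
\end{equation}
{\rm(B)} Almost surely $\bH^{(N)}$ has pure point spectrum, and has an
orthonormal basis of eigenfunctions obeying
$|\Psi_i(\bx)|\le C_i(\omega)\,|g|^{-c\|\bx\|/2}$.

\smallskip\noindent
{\rm(C)} If $\rho$ has bounded variation on $\R$, then \eqref{corr} holds with
$d_S$ in place of $d_H$. The constants then depend also on the total variation
of $\rho$.
\end{Thm}

The second result concerns the Bethe lattice $\T$, the infinite tree in which
every vertex has degree $K\ge3$. Let $\Sigma_{\rm ac}=\Sigma_{\rm ac}(g)$ be the
almost sure absolutely continuous (AC) spectrum of $\bH^{(1)}$.

\begin{Thm}\label{ac}
On $\T$, for every $g$ and $N$ and every interaction satisfying {\rm(ii)},
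almost surely
\[
 \spec_{\rm ac}\bH^{(N)}\supset\Sigma_{\rm ac}+\dots+\Sigma_{\rm ac}
 \qquad(N\text{ summands}).
\]
This remains true for the restrictions of $\bH^{(N)}$ to symmetric and to
antisymmetric functions.
\end{Thm}

Klein \cite{K98} proved that for every $0<E<2\sqrt{K-1}$ there is $g_0>0$,
depending on $E$, $K$ and $\rho$, such that $\Sigma_{\rm ac}\supset[-E,E]$ for
$|g|<g_0$. With his theorem we obtain

\begin{Cor}[Anderson transition]
Consider $N$ interacting bosons, fermions or distinguishable particles on $\T$.
For $|g|<g_0$ the AC spectrum almost surely contains $[-NE,NE]$. For
$|g|\ge K^C$ the spectrum is almost surely pure point. Neither threshold depends
on the strength of the interaction.
\end{Cor}

\noindent\textbf{Remarks. 1.} The operator \eqref{H} commutes with
permutations. Theorem \ref{main} therefore applies to the $N$-particle sectors
of the disordered Bose--Hubbard and Fermi--Hubbard models and, on regular
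graphs, of the random-field XXZ model. The bound \eqref{corr} does not involve
the size of the graph, so it holds uniformly over finite expanders and random
regular graphs.

\smallskip\noindent\textbf{2.} The number $N$ is fixed, and our exponent $C$
grows rapidly with $N$. We make no claim about a positive density of particles.
For one particle on $\T$, and suitable $\rho$, the threshold is of order
$K\ln K$ as $K\to\infty$ \cite{AAT73,B14}. By Theorem \ref{ac}, a power of $K$
is thus unavoidable, but we have not tried to find the best one. We do not
describe intermediate values of $g$, and we do not assert that the spectrum is
\emph{purely} AC at weak disorder.

\medskip
The proof of Theorem \ref{main} rests on the central idea of \cite{CS09}. If a
configuration splits into two distant groups, then in a box around it the
Hamiltonian is a sum of two independent Hamiltonians with fewer particles. Such
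partially interactive boxes are controlled by induction on the number of
particles. From \cite{AW09} we take the fractional-moment bound of Lemma
\ref{apriori} and the sorting of configurations by their diameter. Decoupling
by removal of vertices goes back to \cite{AM93,ASFH01}. For a spin chain,
fractional moments are combined with an induction on the energy in \cite{EK22}.
The passage from fixed to variable energy in Section \ref{sec:loc} follows
ideas of \cite{C14,CS17}, where bounds in the distance $d_S$ are also discussed.

The new step is in Section \ref{sec:II}. Starting from a configuration of
diameter $\delta$, we remove from the graph the $\delta$-neighbourhood of its
positions and expand the Green's function at the last exit from this set. The
induction hypothesis gives a gain exponential in $\delta$, and it uses only the
potential in the removed set. The exit configuration may have any diameter
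$\delta'$, and the number of possibilities is exponential in $\delta'$. This
cost is covered by the gain at the \emph{next} step. The resulting inequality is
linear, so the decay rate is reduced only once for each added particle.

\section{The $N$-particle inductive scheme}\label{sec:scheme}

Replacing $V$ by $-V$ if necessary, we assume $g>0$. Constants $C$ may change
from line to line, and depend only on the parameters listed in Theorem
\ref{main}. Since $K\ge2$, any such constant is bounded by a power of $K$. The
words ``$g$ large'' will always mean $g\ge K^C$.

\begin{Def}
An $n$-particle \emph{domain} is a product
$\bL=\Lambda_1\times\dots\times\Lambda_n$ of finite subsets of $\cV$. The
\emph{box} of integer radius $R\ge0$ around $\bx$ is the domain
$\bB_R(\bx)=\{\bz:d(\bx,\bz)\le R\}$. It has at most $K^{n(R+1)}$ elements.
\end{Def}

Let $\bH_\bL$ be the restriction of $\bH^{(n)}$ to $\ell^2(\bL)$, and put
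\[
 \bG_\bL(\bx,\by;E)=\langle\delta_\bx,(\bH_\bL-E)^{-1}\delta_\by\rangle,
 \qquad E\in\R.
\]
This kernel is real and symmetric. We set it equal to zero if $\bx$ or $\by$ is
outside $\bL$, and we omit $E$ when it is fixed. For given $E$ the inverse
exists almost surely. Indeed, $\det(\bH_\bL-E)$ is a polynomial in the variables
$V(u)$, and it is not identically zero because adding $t$ to all of them adds
$ngt$ to $\bH_\bL$.

If $\bL'\subset\bL$, $\by\in\bL'$ and $\bx\in\bL\setminus\bL'$, the resolvent
identity gives
\begin{equation}\label{GRI}
 \bG_\bL(\bx,\by)=-\sum_{\substack{\bw\in\bL\setminus\bL',\ \bw'\in\bL'\\ \bw\sim\bw'}}
 \bG_\bL(\bx,\bw)\,\bG_{\bL'}(\bw',\by).
\end{equation}

For $W\subset\cV$, let $\E_W$ denote integration over the variables $V(u)$,
$u\in W$, with the others held fixed. The next lemma is a version of
\cite[Theorem 2.1]{AW09}; we prove it in Appendix \ref{app:av}.

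\begin{Lem}\label{apriori}
Let $g$ be large and let $W$ meet both $\Pi\bx$ and $\Pi\by$. Then for every
domain $\bL$, every $E\in\R$ and $t\in\{\frac14,\frac12,\frac34\}$, almost surely
\[
 \E_W|\bG_\bL(\bx,\by;E)|^t\le g^{-1/8}.
\]
\end{Lem}

The induction is carried by the following property.
\begin{equation}\label{FM}
 \FM{n}\qquad
 \begin{array}{l}
 \text{There is $c_n>0$ such that, for $g$ large, all $n$-particle domains $\bL$,}\\
 \text{all $E\in\R$ and all $\bx,\by$:}\qquad
 \E|\bG_\bL(\bx,\by;E)|^{1/4}\le g^{-c_n(d(\bx,\by)+1)}.
 \end{array}
\end{equation}
The constant $c_n$ may depend only on $N$ and $r_0$. Note that \eqref{FM}
involves the largest of our three distances.

\begin{Thm}\label{step}
Let $1\le n\le N$. If \FM{k} holds for all $1\le k<n$, then \FM{n} holds.
\end{Thm}

For $n=1$ the hypothesis is empty, so Theorem \ref{step} yields \FM{N}. From now
until the end of Section \ref{sec:II} we fix $n$ and $E$, assume this
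hypothesis, and take $g$ large. Set $c'=\min\{1,c_1,\dots,c_{n-1}\}$.

\begin{Def}
Let $\delta_0=4N(r_0+1)$. A configuration $\bx$ is \emph{spread} if
$\diam\bx\ge\delta_0$, and \emph{tight} otherwise.
\end{Def}

Every one-particle configuration is tight. Spread configurations have the
following property, proved in Appendix \ref{app:geom}.

\begin{Lem}\label{split}
Let $\bx\in\cV^n$ be spread and let $R\le\diam\bx/(4n)$. Then there is a
partition of $\{1,\dots,n\}$ into non-empty sets $J'$, $J''$ such that
$\bigcup_{j\in J'}B_R(x_j)$ and $\bigcup_{j\in J''}B_R(x_j)$ are at distance
greater than $r_0$.
\end{Lem}

In the terminology of \cite{CS09}, the box $\bB_R(\bx)$ is then partially
interactive.

Write $D=d(\bx,\by)$. If $D<10\delta_0$, Lemma \ref{apriori} already gives
\begin{equation}\label{short}
 \E|\bG_\bL(\bx,\by)|^{1/4}\le g^{-(D+1)/(80\delta_0)}.
\end{equation}
For $D\ge10\delta_0$ we distinguish two cases:

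\smallskip\noindent
(I) $\diam\by>D/10$;

\smallskip\noindent
(II) $\diam\by\le D/10$.

\smallskip\noindent
They are the subject of Sections \ref{sec:I} and \ref{sec:II}, respectively.

\section{Case I: Partially interactive boxes}\label{sec:I}

\begin{Lem}\label{PI}
Let $\bx\in\bL$ be spread, let $0\le R\le\diam\bx/(4n)$, and put
$\bB=\bL\cap\bB_R(\bx)$. If $\bz\in\bB$ and $d(\bx,\bz)=R$, then
\[
 \E|\bG_\bB(\bx,\bz)|^{1/4}\le\big(K^ng^{-c'}\big)^{R+1}.
\]
\end{Lem}

\begin{proof}
Take the partition of Lemma \ref{split} and write $\bx=(\bx',\bx'')$,
$\bz=(\bz',\bz'')$ accordingly. Then $\bB=\bB'\times\bB''$, where $\bB'$ and
$\bB''$ are domains with fewer than $n$ particles, and
\[
 \bH_\bB=\bH_{\bB'}\otimes\mathbf I+\mathbf I\otimes\bH_{\bB''}.
\]
The operators $\bH_{\bB'}$ and $\bH_{\bB''}$ are independent, because they
involve the potential on disjoint sets. Interchanging $J'$ and $J''$ if needed,
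we may assume $d(\bx'',\bz'')=R$. Let $\lambda_i$ and $\varphi_i$ be the
eigenvalues and real orthonormal eigenfunctions of $\bH_{\bB'}$. Then
\[
 \bG_\bB(\bx,\bz;E)=\sum_i\varphi_i(\bx')\varphi_i(\bz')\,
 \bG_{\bB''}(\bx'',\bz'';E-\lambda_i).
\]
There are at most $K^{n(R+1)}$ terms, and $|\varphi_i|\le1$. Condition on
$\bH_{\bB'}$ and apply the induction hypothesis to $\bB''$ at each of the
energies $E-\lambda_i$.
\end{proof}

We next transfer this bound from the box to the whole domain. It is essential
that the result holds \emph{conditionally} on the potential away from $\bx$.

\begin{Lem}\label{cond}
Let $\bx\in\bL$ be spread, let $0\le R\le\diam\bx/(4n)$, and let
$d(\bx,\bw)>R$. Suppose that $W\subset\cV$ contains all the balls $B_R(x_j)$
and meets $\Pi\bw$. Then, almost surely,
\[
 \E_W|\bG_\bL(\bx,\bw)|^{1/4}\le g^{-c'(R+1)/5}.
\]
\end{Lem}

\begin{proof}
We may assume $\bw\in\bL$. Let $\bB=\bL\cap\bB_R(\bx)$. By \eqref{GRI} and
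symmetry,
\[
 |\bG_\bL(\bx,\bw)|^{1/4}\le
 \sum_{\substack{\bz\in\bB,\ \bz'\in\bL\setminus\bB\\ \bz\sim\bz'}}
 |\bG_\bB(\bx,\bz)|^{1/4}\,|\bG_\bL(\bz',\bw)|^{1/4}.
\]
There are at most $nK\cdot K^{n(R+1)}\le K^{2n(R+1)}$ terms, and
$d(\bx,\bz)=R$ in each. Fix one of them and put $X=|\bG_\bB(\bx,\bz)|$,
$Y=|\bG_\bL(\bz',\bw)|$.

The variable $X$ depends only on the potential in $W$. Since $\bx$ is spread, we
have $n\ge2$, so $\bz'$ shares a position with $\bz$, and this position is in
$W$. Lemma \ref{apriori} therefore gives $\E_WY^{1/2}\le1$, as well as
$\E X^{3/4}\le1$. Using the Cauchy--Schwarz inequality twice,
\[
 \E_W(XY)^{1/4}\le\big(\E X^{1/2}\big)^{1/2}
 \le\big(\E X^{1/4}\big)^{1/4}\big(\E X^{3/4}\big)^{1/4}
 \le\big(\E X^{1/4}\big)^{1/4}.
\]
By Lemma \ref{PI} the whole sum is at most $(K^{3n}g^{-c'/4})^{R+1}$. This
proves the claim once $g^{c'/20}\ge K^{3n}$.
\end{proof}

\begin{Thm}\label{caseI}
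In case {\rm(I)}, $\ \E|\bG_\bL(\bx,\by)|^{1/4}\le g^{-c'(D+1)/(200n)}$.
\end{Thm}

\begin{proof}
Here $\diam\by>D/10\ge\delta_0$, so $\by$ is spread. Apply Lemma \ref{cond}
around $\by$, with $\bw=\bx$, $W=\cV$ and $R=\lfloor D/(40n)\rfloor$. We have
$R<D$, $R\le\diam\by/(4n)$ and $R+1\ge(D+1)/(40n)$.
\end{proof}

\section{Case II: Transport of a cluster}\label{sec:II}

With each configuration we associate a set of vertices whose size is adapted to
its diameter:
\[
 W(\bx)=\bigcup_{j=1}^nB_{\diam\bx}(x_j).
\]
Set
\[
 b=\frac15\min\Big\{\frac{c'}{20n},\frac1{8\delta_0}\Big\}.
\]

\begin{Lem}\label{gain}
Let $\bx\in\bL$, $\delta=\diam\bx$, and let $\Pi\bw$ meet $W(\bx)$. If $\bx$ is
tight, or if $d(\bx,\bw)>\delta/(4n)$, then almost surely
\begin{equation}\label{gaineq}
 \E_{W(\bx)}|\bG_\bL(\bx,\bw)|^{1/4}\le g^{-5b(\delta+1)}.
\end{equation}
\end{Lem}

\begin{proof}
If $\bx$ is tight, then $5b(\delta+1)\le5b\delta_0\le1/8$, and Lemma
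\ref{apriori} applies. Otherwise use Lemma \ref{cond} with
$R=\lfloor\delta/(4n)\rfloor$, for which $R+1\ge(\delta+1)/(4n)$.
\end{proof}

The following lemma takes the place of the induction on scales.

\begin{Lem}\label{renewal}
For every domain $\bL_0$ and all $\bx,\by\in\bL_0$,
\begin{equation}\label{ren}
 \E|\bG_{\bL_0}(\bx,\by)|^{1/4}\le g^{-b\,(d(\bx,\by)-5\diam\by)}.
\end{equation}
\end{Lem}

\begin{proof}
Fix $\bL_0$ and $\by$, and define
\begin{equation}\label{F}
 F=\max_{\bL\subset\bL_0}\ \max_{\bx\in\bL_0}\
 g^{\,b(d(\bx,\by)+2\diam\bx)}\ \E|\bG_\bL(\bx,\by)|^{1/4},
\end{equation}
where $\bL$ runs over domains. This is a maximum of finitely many numbers, each
finite by Lemma \ref{apriori}. It suffices to show that $F\le g^{5b\diam\by}$.
We may assume $F>0$. Let the maximum be attained at $\bL$ and $\bx$; then
$\bx,\by\in\bL$. Put $\delta=\diam\bx$ and $W=W(\bx)$.

\smallskip\noindent
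\textbf{(1)} \emph{The set $W$ meets $\Pi\by$.} Suppose it does not. Let
\[
 \bL'=(\Lambda_1\setminus W)\times\dots\times(\Lambda_n\setminus W).
\]
Then $\by\in\bL'$ and $\bx\notin\bL'$, so \eqref{GRI} applies. In each of its
terms $\bw$ has exactly one particle in $W$. If $n\ge2$, another particle of
$\bw$ is outside $W$, and hence $d(\bx,\bw)>\delta$. If $n=1$, then $\bx$ is
tight. Thus \eqref{gaineq} holds for every $\bw$ that occurs. The factor
$\bG_{\bL'}(\bw',\by)$ does not depend on the potential in $W$. Integrating
first over that potential, we obtain
\begin{equation}\label{linear}
 \E|\bG_\bL(\bx,\by)|^{1/4}\le nK\,g^{-5b(\delta+1)}
 \sum_{\bw'}\E|\bG_{\bL'}(\bw',\by)|^{1/4}.
\end{equation}
The sum is over those $\bw'\in\bL'$ which have a position adjacent to $W$. The
factor $nK$ bounds the number of neighbours $\bw$ of $\bw'$.

Consider such a $\bw'$ with $\diam\bw'=\delta'$. One of its positions is within
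distance $\delta+1$ of $\Pi\bx$, so
\[
 d(\bx,\bw')\le2\delta+1+\delta'.
\]
There are therefore at most $K^{n(2\delta+\delta'+2)}$ such configurations. For
each of them, \eqref{F} and the triangle inequality give
\[
 \E|\bG_{\bL'}(\bw',\by)|^{1/4}\le F\,g^{-b(d(\bw',\by)+2\delta')}
 \le F\,g^{-b(d(\bx,\by)-2\delta-1+\delta')}.
\]
Insert this in \eqref{linear} and multiply by $g^{b(d(\bx,\by)+2\delta)}$:
\[
 F\le F\cdot nK^{2n+1}g^{-4b}\,\big(K^{2n}g^{-b}\big)^{\delta}
 \sum_{\delta'\ge0}\big(K^ng^{-b}\big)^{\delta'}.
\]
For $g^b\ge4nK^{2n+1}$ the right-hand side is at most $F/2$, a contradiction.

\smallskip\noindent
\textbf{(2)} By step (1), some position of $\by$ is within distance $\delta$ of
$\Pi\bx$, whence $d(\bx,\by)\le2\delta+\diam\by$. If $\bx$ is tight, or if
$d(\bx,\by)>\delta/(4n)$, then Lemma \ref{gain} with $\bw=\by$ yields
\[
 F\le g^{\,b(4\delta+\diam\by)}\,g^{-5b(\delta+1)}\le g^{\,b\diam\by}.
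\]
Otherwise $d(\bx,\by)\le\delta/4$. Then $\delta\le\diam\by+\delta/2$, that is,
$\delta\le2\diam\by$. By Lemma \ref{apriori},
\[
 F\le g^{\,b(\delta/4+2\delta)}\le g^{\,5b\diam\by}.\qedhere
\]
\end{proof}

\begin{Thm}\label{caseII}
In case {\rm(II)}, $\ \E|\bG_\bL(\bx,\by)|^{1/4}\le g^{-b(D+1)/4}$.
\end{Thm}

\begin{proof}
In \eqref{ren} we have $D-5\diam\by\ge D/2\ge(D+1)/4$.
\end{proof}

The bound \eqref{short} and Theorems \ref{caseI} and \ref{caseII} establish
\FM{n} with
\[
 c_n=\min\Big\{\frac1{80\delta_0},\ \frac{c'}{200n},\ \frac b4\Big\}.
\]
This completes the proof of Theorem \ref{step}.

\section{From Green's functions to localisation}\label{sec:loc}

In this section $n=N$, $\bH=\bH^{(N)}$ and $g$ is large. We deduce Theorem
\ref{main} from \FM{N}. Each estimate uses a single box whose radius is
comparable with the distance in question, so exponential volume factors are
harmless.

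Let $\mu_{\bx,\by}(I)=\langle\delta_\bx,\one_I(\bH)\delta_\by\rangle$. Then
$Q(\bx,\by)=|\mu_{\bx,\by}|(\R)$ is symmetric in $\bx,\by$ and at most $1$.
Given an integer $R\ge0$, put
\[
 M=K^{N(R+1)},\qquad\tau=g^{-c_N(R+1)/3}.
\]

\begin{Def}
The \emph{singular set} $I_\bx\subset\R$ of the box $\bB=\bB_R(\bx)$ consists of
the eigenvalues of $\bH_\bB$ and of those $E$ for which
$|\bG_\bB(\bx,\bz;E)|>\tau$ for some $\bz$ with $d(\bx,\bz)=R$.
\end{Def}

\begin{Lem}\label{singular}
The set $I_\bx$ has at most $3M^2$ connected components. Its Lebesgue measure
satisfies
\begin{equation}\label{size}
 \E|I_\bx|\le6NM^2g\,\tau,
\end{equation}
and for every $\by$,
\begin{equation}\label{off}
 |\mu_{\bx,\by}|(\R\setminus I_\bx)\le NKM\tau.
\end{equation}
\end{Lem}

\begin{proof}
As a function of $E$, each $\bG_\bB(\bx,\bz;E)$ is real and rational, vanishes
at infinity, and has degree at most $M$. It takes the values $\pm\tau$ at no
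more than $2M$ points. So $I_\bx$ is a union of at most $2M^2$ intervals and
$M$ points.

Every point of $I_\bx$ is within $1/\tau$ of $\spec\bH_\bB$, and hence within
$1/\tau+N(g+K)\le3Ng/\tau$ of one of the numbers $U(\bz)$, $\bz\in\bB$. Thus
$I_\bx$ lies in a non-random set of measure at most $6NMg/\tau$. For each $E$,
\FM{N} and Chebyshev's inequality give $\P\{E\in I_\bx\}\le M\tau^{-1/4}\tau^3$.
Now \eqref{size} follows from Fubini's theorem.

For each $\bz$, the spectral theorem gives the identity of measures
$\sum_{\bz'}\bH(\bz,\bz')\mu_{\bz',\by}(dE)=E\,\mu_{\bz,\by}(dE)$. Solving these
equations for $\bz\in\bB$, we find that, outside $\spec\bH_\bB$,
\[
 \mu_{\bx,\by}(dE)=-\sum_{\substack{\bz\in\bB,\ \bz'\notin\bB\\ \bz\sim\bz'}}
 \bG_\bB(\bx,\bz;E)\,\mu_{\bz',\by}(dE).
\]
There are at most $NKM$ terms, $d(\bx,\bz)=R$ in each, and every
$\mu_{\bz',\by}$ has total variation at most $1$. This proves \eqref{off}.
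\end{proof}

We need two more facts. The first is the standard spectral averaging bound (cf.\
\cite{CH94}), and the second is geometric. They are proved in Appendices
\ref{app:av} and \ref{app:geom}.

\begin{Lem}\label{specav}
Let $u\in\Pi\by$, and let the Borel set $I$ be independent of $V(u)$. Then
$\E_{\{u\}}\,\mu_{\by,\by}(I)\le\|\rho\|_\infty|I|/g$.
\end{Lem}

\begin{Lem}\label{charge}
If $d_S(\bx,\by)>4NR$, there exist a set $\Gamma\subset\cV$ with
$|\Gamma|\le2NK^{R+1}$ and integers $n_\bx\ne n_\by$ such that every
configuration in $\bB_R(\bx)$ has exactly $n_\bx$ particles in $\Gamma$, and
every configuration in $\bB_R(\by)$ has exactly $n_\by$.
\end{Lem}

\begin{proof}[Proof of Theorem \ref{main}]
(A) Let $D=d_H(\bx,\by)$; we may assume $D\ge1$. By symmetry we may also assume
that some $u\in\Pi\by$ has $d(u,\Pi\bx)=D$. Take $R=D-1$. Then $I_\bx$ is
determined by the variables other than $V(u)$. The Cauchy--Schwarz inequality
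gives $|\mu_{\bx,\by}|(I_\bx)\le\mu_{\by,\by}(I_\bx)^{1/2}$. By Lemmas
\ref{singular} and \ref{specav},
\[
 \E\,Q(\bx,\by)\le NKM\tau+\big(6N\|\rho\|_\infty M^2\tau\big)^{1/2}
 \le K^{C(R+1)}\tau^{1/2}\le\tau^{1/3}=g^{-c_ND/9}
\]
for $g$ large. So \eqref{corr} holds for any $c\le c_N/9$.

\smallskip
(B) At most $(NK^{D+1})^N$ configurations $\by$ have $d_H(\bx,\by)=D$. Increase
$C$ so that $g^{c/2}>K^N$. Then (A) shows that, almost surely,
\begin{equation}\label{sum}
 \sum_\by g^{\,c\,d_H(\bx,\by)/2}\,Q(\bx,\by)<\infty\qquad\text{for all }\bx.
\end{equation}
The functions $e^{-it\bH}\delta_\bx$, $t\in\R$, are all dominated by
$Q(\bx,\cdot)\in\ell^2$. By the RAGE theorem \cite{RS79}, each $\delta_\bx$
belongs to the pure point subspace, so the spectrum is pure point.

The eigenspace of an eigenvalue $E$ is spanned by the vectors
$\one_{\{E\}}(\bH)\delta_\bx$. These are dominated by $Q(\bx,\cdot)$ as well.
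Since $d_H(\bx,\by)\ge\|\by\|-\|\bx\|$, they have the stated decay by
\eqref{sum}. The Gram--Schmidt procedure forms only finite linear combinations,
and so preserves this decay.

\smallskip
(C) Let $D=d_S(\bx,\by)\ge1$ and $R=\lfloor(D-1)/(4N)\rfloor$, so that
$4NR<D\le4N(R+1)$. Let $Z$ be the set of potentials for which
$I_\bx\cap I_\by\ne\emptyset$. Applying \eqref{off} to both boxes, we get
\begin{equation}\label{QZ}
 \E\,Q(\bx,\by)\le2NKM\tau+\P\{V\in Z\}.
\end{equation}

Take $\Gamma$ from Lemma \ref{charge}. Replacing $V$ by $V+t\one_\Gamma$ adds
the scalars $gn_\bx t$ and $gn_\by t$ to the two box Hamiltonians, and
translates $I_\bx$ and $I_\by$ by these amounts. Hence
\[
 V+t\one_\Gamma\in Z\iff g(n_\bx-n_\by)\,t\in I_\by(V)-I_\bx(V).
\]
By the bound on the number of components, the set of such $t$ has measure at
most $3M^2(|I_\bx|+|I_\by|)/g$. By \eqref{size}, this has expectation at most
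$36NM^4\tau$.

Let $\mathfrak v$ be the total variation of $\rho$. Then
$\|\rho(\cdot-t)-\rho\|_1\le\mathfrak v|t|$, and therefore
\[
 \P\{V\in Z\}\le\P\{V+t\one_\Gamma\in Z\}+|\Gamma|\,\mathfrak v\,|t|.
\]
Averaging over $0\le t\le\tau^{1/2}$ gives
$\P\{V\in Z\}\le(36NM^4+|\Gamma|\mathfrak v)\,\tau^{1/2}$. Together with
\eqref{QZ}, this yields, for $g$ large,
\[
 \E\,Q(\bx,\by)\le K^{C(R+1)}\tau^{1/2}\le\tau^{1/3}\le g^{-c_ND/(36N)}.\qedhere
\]
\end{proof}

\section{Extended states on the Bethe lattice}

We prove Theorem \ref{ac} by finding an invariant subspace on which the
particles never meet. We use the Kato--Rosenblum theorem \cite{RS79}: two
self-adjoint operators which differ by an operator of finite rank have
unitarily equivalent AC parts.

Write $h=\bH^{(1)}$ and root $\T$ at $o$. For $u\ne o$, let $\T_u$ be the
subtree formed by $u$ and its descendants, and let $h_u$ be the restriction of
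$h$ to $\ell^2(\T_u)$. Denote by $\cK_u$ the orthogonal complement, in
$\ell^2(\T_u)$, of the cyclic subspace generated by $h_u$ and $\delta_u$.

\begin{Lem}\label{dark}
The space $\cK_u$, viewed as a subspace of $\ell^2(\T)$, is invariant under $h$.
If $\Sigma_{\rm ac}\ne\emptyset$, then almost surely every $\cK_u$ contains a
unit vector whose spectral measure is AC and has support $\Sigma_{\rm ac}$.
\end{Lem}

\begin{proof}
The space $\cK_u$ is invariant under $h_u$, and its elements vanish at $u$.
Since $u$ is the only vertex of $\T_u$ with a neighbour outside $\T_u$, we have
$h=h_u$ on $\cK_u$. This proves the first assertion.

Let $m_u(E)\in\{0,1,\dots,\infty\}$ be the multiplicity function of the AC part
of $h_u$. Deleting the edges from $u$ to its $K-1$ children is a perturbation of
finite rank. Therefore
\begin{equation}\label{mult}
 m_u(E)=\sum_{v\text{ a child of }u}m_v(E)\qquad\text{for a.e. }E.
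\end{equation}
Up to a null set, $\{m_u>0\}$ is the set of $E$ at which
$\operatorname{Im}\langle\delta_v,(h_u-E-i0)^{-1}\delta_v\rangle$ exists and is
finite and positive for some $v\in\T_u$. We use this description, which is
jointly measurable in $E$ and $\omega$.

The probability $p(E)=\P\{m_u(E)=0\}$ does not depend on $u$. The subtrees of
different children are independent, so \eqref{mult} gives $p=p^{K-1}$ almost
everywhere. As $K-1\ge2$, it follows that $p\in\{0,1\}$ almost everywhere. Put
$S=\{E:p(E)=0\}$. By Fubini's theorem, almost surely $\{m_u>0\}=S$ up to a null
set, for all $u\ne o$. Deleting the edges at $o$ shows that $\Sigma_{\rm ac}$ is
the essential closure of $S$.

Using \eqref{mult} again, we see that $m_u\ge2$ almost everywhere on $S$. A
cyclic subspace has multiplicity at most one. So the AC part of $h_u$ on $\cK_u$
has multiplicity at least one almost everywhere on $S$. Hence $\cK_u$ contains a
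unit vector whose spectral measure is equivalent to Lebesgue measure on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
Assume $\Sigma_{\rm ac}\ne\emptyset$. Choose vertices $u_1,\dots,u_N$ at the
same distance from $o$ and at mutual distances greater than $r_0$. The subtrees
$\T_{u_j}$ are then also at mutual distances greater than $r_0$, so $U=0$ on
$\T_{u_1}\times\dots\times\T_{u_N}$. By Lemma \ref{dark}, the space
\[
 \cK=\cK_{u_1}\otimes\dots\otimes\cK_{u_N}
\]
is invariant under $\bH^{(N)}$, which acts on it as the sum of $N$ copies of $h$.

Let $f_j\in\cK_{u_j}$ be the vectors provided by the lemma. The spectral measure
of $f_1\otimes\dots\otimes f_N$ is the convolution of the spectral measures of
the $f_j$. It is AC, and its support is
$\Sigma_{\rm ac}+\dots+\Sigma_{\rm ac}$.

The images of $\cK$ under the $N!$ permutations of the particles are invariant
subspaces with disjoint supports. Consequently, the normalised symmetrisation
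and antisymmetrisation of $f_1\otimes\dots\otimes f_N$ have this same spectral
measure.
\end{proof}

\appendix
\section{Geometric lemmas}\label{app:geom}

\begin{proof}[Proof of Lemma \ref{split}]
Let $\delta=\diam\bx\ge\delta_0$; in particular $n\ge2$. Join the indices $i$
and $j$ if $d(x_i,x_j)<\delta/(n-1)$. If the resulting graph were connected, we
would have $\diam\bx<\delta$. So we may take one of its components for $J'$ and
the remaining indices for $J''$. The two unions of balls are then at distance at
least
\[
 \frac{\delta}{n-1}-2R\ge\frac{\delta}{2n}\ge2(r_0+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{charge}]
Consider the $2N$ labelled points $x_1,\dots,x_N,y_1,\dots,y_N$, and join two of
them if their distance is at most $2R$. Each component has diameter at most
$4NR$. If every component contained equally many points $x_j$ and $y_j$, a
matching within components would give $d_S(\bx,\by)\le4NR$. Hence some component
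contains $n_\bx$ of the $x_j$ and $n_\by\ne n_\bx$ of the $y_j$.

Let $\Gamma$ be the union of the balls of radius $R$ around the points of this
component. The ball of radius $R$ around any of the other points is disjoint
from $\Gamma$, and the assertion follows.
\end{proof}

\section{Averaging over one or two vertices}\label{app:av}

Let $\cN_u$ be the operator of multiplication by the number of particles at $u$.
The variable $V(u)$ enters the Hamiltonian through the term $gV(u)\cN_u$.

\begin{proof}[Proof of Lemma \ref{apriori}]
We may assume $\bx,\by\in\bL$. Choose $u\in W\cap\Pi\bx$ and
$v\in W\cap\Pi\by$. It is enough to integrate over $V(u)$ and $V(v)$.

Suppose first that $u\ne v$. Write $V(u)=\xi+\eta$, $V(v)=\xi-\eta$ and
$\cN=\cN_u+\cN_v$. For fixed $\eta$ we have $\bH_\bL-E=A+g\xi\cN$, where $A$
does not depend on $\xi$. Let $P$ be the projection onto the configurations with
$\cN\ge1$, among which are $\bx$ and $\by$. The complementary diagonal block is
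$\bH_{\bL'}-E$, where $\bL'$ is obtained by removing $u$ and $v$ from every
factor of $\bL$. This block involves neither $V(u)$ nor $V(v)$, and it is almost
surely invertible. The Schur complement formula gives
\[
 P(\bH_\bL-E)^{-1}P=\cN^{-1/2}(A'+g\xi)^{-1}\cN^{-1/2}
\]
on the range of $P$, with a real symmetric matrix $A'$ independent of $\xi$.
Diagonalising $A'$, we obtain
\[
 \bG_\bL(\bx,\by)=\sum_i\frac{\gamma_i}{a_i+g\xi},\qquad
 \gamma_i\in\R,\quad\sum_i|\gamma_i|\le1.
\]

Boole's identity (see \cite{AW15}) states that, for positive $\gamma_i$ and
$\lambda>0$, the set of $s\in\R$ with $|\sum_i\gamma_i/(a_i+s)|>\lambda$ has
measure $2\sum_i\gamma_i/\lambda$. Apply it separately to the positive and the
negative coefficients. This shows that $|\bG_\bL(\bx,\by)|>\lambda$ on a set of
$\xi$ of measure at most $4/(g\lambda)$. The joint density of $(\xi,\eta)$ is at
most $2\|\rho\|_\infty^2$, and $|\eta|\le1$. Hence the conditional probability
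that $|\bG_\bL(\bx,\by)|>\lambda$ is at most $16\|\rho\|_\infty^2/(g\lambda)$.

If $u=v$, the same argument applies with $\xi=V(u)$ and $\cN=\cN_u$. It gives
the same bound, because $\|\rho\|_\infty\ge1/2$. Integrating over $\lambda$,
\[
 \E_W|\bG_\bL(\bx,\by)|^t\le\frac1{1-t}\Big(\frac{16\|\rho\|_\infty^2}{g}\Big)^t.
\]
For $\frac14\le t\le\frac34$ and $g\ge8^8\|\rho\|_\infty^4$, this is at most
$g^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{specav}]
Write $\bH=A+gV(u)\cN_u$, and let $k\ge1$ be the number of particles of $\by$ at
$u$. For $\operatorname{Im}z>0$, the function
\[
 f(s)=\langle\delta_\by,(A+s\cN_u-z)^{-1}\delta_\by\rangle
\]
is analytic in a neighbourhood of the half-plane $\operatorname{Im}s\le0$. The
Schur complement formula on the range of $\cN_u$ shows that
$f(s)=(ks)^{-1}+O(|s|^{-2})$ as $|s|\to\infty$ in that half-plane. Closing the
contour there, we get $\int_\R\operatorname{Im}f(s)\,ds=\pi/k$.

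Thus the measure
$I\mapsto\int_\R\langle\delta_\by,\one_I(A+s\cN_u)\delta_\by\rangle\,ds$ has a
constant Poisson integral, and equals $|I|/k$. It remains to substitute
$s=gV(u)$ and to bound the density of $V(u)$ by $\|\rho\|_\infty$.
\end{proof}

\end{document}
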